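# Higher Rips constructions and vanishing of group cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which groups are quotients of a hyperbolic group by a normal subgroup that has higher property $[T_n]$ and is of type $FP_n(\mathbb Q)$. More generally, we show that up to any fixed degree, the cohomology of any finite complex with unitary coefficients is realized by a hyperbolic group. We also prove that the quotients of hyperbolic groups by finitely presented normal subgroups are exactly the groups of type $F_3$.

## 1 Introduction

Garland [Ga] discovered that a spectral condition on the links of a building, which he regarded as positive curvature, forces cohomology to vanish. Ballmann and Świątkowski [BŚ] extended this to general complexes and unitary coefficients. Dymara and Januszkiewicz [DJ] recast it in terms of angles, and Grinbaum-Reizis and Oppenheim [GRO] reduced it to the positive definiteness of a cosine matrix. In the language of Bader and Sauer [BS], these results establish *property $[T_n]$*: $H^i(\Gamma,\pi)=0$ for every unitary representation $\pi$ and every $1\le i\le n$. Their main applications concern algebraic and Kac–Moody groups (see [BS], [Ma]).

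How far is this positive curvature compatible with Gromov hyperbolicity? In degree one the answer is known. Rips [Ri] wrote every finitely presented group $Q$ as $\Gamma/N$, with $\Gamma$ hyperbolic and $N$ finitely generated, and Ollivier and Wise [OW] arranged that $N$ has property (T). Then $H^1(\Gamma,\pi)=H^1(Q,\pi^N)$, so hyperbolicity does not restrict the first unitary cohomology.

These constructions are two-dimensional and say nothing about higher degrees. Arenas [Ar] raised the dimension of $\Gamma$, with a finitely generated kernel. Mosher [Mo] showed that $Q$ is hyperbolic whenever $N$ is. Non-hyperbolic kernels with higher finiteness properties were found by Brady [Br] and, in all degrees, in [LMP] and [LP], but there $Q$ is abelian. We treat arbitrary $Q$ in every degree.

**Theorem 1.1.** *Let $n\ge1$. For a group $Q$ the following are equivalent.*

1. *$Q$ is finitely presented and of type $FP_{n+1}(\mathbb Q)$.*
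2. *$Q\cong\Gamma/N$, where $\Gamma$ is hyperbolic and $N$ is of type $FP_n(\mathbb Q)$.*
3. *$Q\cong\Gamma/N$, where $\Gamma$ is torsion-free hyperbolic, and $N$ is of type $FP_n(\mathbb Q)$ and has property $[T_n]$.*

In degree two, a different choice of links gives a homotopical statement.

**Theorem 1.2.** *A group $Q$ is the quotient of a hyperbolic group $\Gamma$ by a finitely presented normal subgroup if and only if $Q$ is of type $F_3$. One can choose $\Gamma$ with a finite $3$-dimensional classifying space.*

**Corollary 1.3.** *There is a torsion-free hyperbolic group with a finitely presented subgroup whose membership problem and conjugacy problem are both unsolvable.*

To our knowledge, the closest earlier examples are subgroups of a product of two hyperbolic groups [BBMS].

Theorem 1.1 comes from a more general result. It is a version of the Kan–Thurston theorem [KT] for all unitary coefficients at once.

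**Theorem 1.4.** *Let $K$ be a finite connected complex and $n\ge1$. There is a torsion-free hyperbolic group $\Gamma$ with an epimorphism $\Gamma\to\pi_1K$, whose kernel $N$ satisfies the following.*

1. *$H^i(\Gamma,\pi)\cong H^i(K,\pi^N)$ for every $i\le n$ and every unitary representation $\pi$ of $\Gamma$.*
2. *If $\widetilde H_i(\widetilde K;\mathbb Q)=0$ for $i\le n$, then $N$ has property $[T_n]$ and is of type $FP_n(\mathbb Q)$.*

Taking $K$ to be a wedge of spheres, one can prescribe the set of degrees up to $n$ in which a hyperbolic group has any unitary cohomology. If $K$ is simply connected, take $\pi=\ell^2(\Gamma/\Gamma')$: every finite index subgroup $\Gamma'$ has the Betti numbers of $K$ up to degree $n$. So any simply connected finite complex can play the role of the compact dual in Matsushima's vanishing theorem.

**Remark 1.5.** We do not obtain a kernel that is both finitely presented and Kazhdan, nor a kernel of type $F_n$ for $n\ge3$.

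**Method.** We color the vertices of a negatively curved complex by points of $K$, so that adding one color does not change the low-dimensional topology. This is Morse theory in the sense of Bestvina and Brady [BB].

For Theorem 1.4 we need $7$-large complexes with expanding links. We build them by an induction modeled on those of Januszkiewicz–Świątkowski [JŚ] and Osajda [Os], with cubes replaced by duals of polynomial codes (compare [DLZ]). Short cycles are excluded by a Magnus-type representation twisted by a Frobenius map. The coloring comes from random labeling and deletion, a device used for other purposes by Dikstein [Di].

**Structure of this paper.** Section 2 reduces the theorems to the construction of colored complexes. Sections 3 and 4 carry out the induction. Section 5 proves Theorems 1.4 and 1.1. Section 6, which depends only on Section 2, proves Theorem 1.2 and Corollary 1.3.

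## 2 Complexes colored by a grid

Let $K$ be a finite connected complex. Up to homotopy, $K$ is a union of faces of a cube $[0,1]^D$. Indeed, a simplicial complex on $D$ vertices is homeomorphic to the set of $x$ whose support is a simplex and whose largest coordinate is $1$. For an integer $L\ge2$ put $Z_K=LK\cap\mathbb Z^D$.

A *colored complex* is a finite regular cell complex $Y$ whose vertices have colors in $\mathbb Z^D$, such that the colors of each cell have diameter less than $L/2$ in the supremum norm. We write $Y_Z$ for the union of the cells all of whose colors lie in $Z$, and $Y_z=Y_{\{z\}}$.

A *staircase* is a set $Z$ that becomes a finite nonempty order ideal of $\mathbb N^D$ after a translation and sign changes. Fix such coordinates. If $|Z|>1$ and $z$ is the lexicographically last element, we call the inclusion $Y_{Z\setminus z}\subseteq Y_Z$ a *step*.

An inclusion is an *$n$-equivalence* if it induces isomorphisms on $H_i$ and $H^i$, for $i\le n$, with every local system of $\mathbb Q$-vector spaces on the larger complex.

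**Observation 2.1.** If all steps inside a staircase $Z$ are $n$-equivalences, so is $Y_z\subseteq Y_Z$ for every $z\in Z$. For $z=0$ this follows by induction. Two points differing by a unit vector form a staircase with either one as origin, so we can walk from $0$ to any other $z$. The same holds for inclusions that induce isomorphisms on $\pi_0$ and $\pi_1$.

**Proposition 2.2.** *Let $Y$ be colored by $Z_K$. Assume that every $Y_z$ is nonempty and connected, and that all steps inside $Z_K$ are bijective on $\pi_0$. Then there is an epimorphism $\Gamma=\pi_1Y\to\pi_1K$, whose kernel $N$ satisfies the following.*

1. *Suppose that $Y$ is aspherical, that all steps are $n$-equivalences, and that $H^j(Y_z,\pi)=0$ for $1\le j\le n$ and every unitary local system $\pi$ on $Y_z$. Then both conclusions of Theorem 1.4 hold.*
2. *If all steps induce isomorphisms on $\pi_1$, and $\pi_2K=0$, then $N\cong\pi_1Y_z$.*

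*Proof.* For a face $\sigma$ of $K$, let $Z_\sigma$ be the set of lattice points in the open star of $L\sigma$, and put $Y_\sigma=Y_{Z_\sigma}$. Each $Z_\sigma$ is a staircase.

Every cell lies in some $Y_\sigma$: round one of its colors to the nearest vertex of $LK$. The $\sigma$ for which it does are the faces of a single cube. Hence $Y$ is homotopy equivalent to the homotopy colimit of the $Y_\sigma$ over the face poset of $K$. The $Y_\sigma$ are connected, so the projection to $K$ is onto on $\pi_1$.

(1) By Observation 2.1, all inclusions among the $Y_\sigma$ are $n$-equivalences. So the components of their preimages in $\widetilde Y$ form a covering $K'\to K$. The space $\widetilde Y$ is a homotopy colimit of connected spaces over $K'$, hence $K'=\widetilde K$. It follows that a component $\Phi$ of the preimage of $Y_z$ has stabilizer $N$. That is, $\pi_1Y_z$ maps onto $N$.

In the cohomology spectral sequence of the homotopy colimit, the rows $1\le j\le n$ vanish and row $0$ is $H^*(K,\pi^N)$. This gives the first conclusion. The same argument for $\widetilde Y/N\to\widetilde K$ gives $H^i(N,\pi)\cong H^i(\widetilde K,\pi^N)$ for $i\le n$ and every unitary representation $\pi$ of $N$. If $\widetilde K$ is rationally $n$-acyclic, this is property $[T_n]$.

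In that case, consider also the rational homology spectral sequence of $\widetilde Y\to\widetilde K$. Its rows $j\le n$ are $H_*(\widetilde K)\otimes H_j(\Phi)$, and $\widetilde Y$ is contractible. The first nonzero $H_j(\Phi)$ with $1\le j<n$ would have to be killed by $H_{j+1}(\widetilde K)=0$. So $\Phi$ is rationally $(n-1)$-acyclic. Since $N$ acts on $\Phi$ freely and cocompactly, $N$ is of type $FP_n(\mathbb Q)$.

(2) Replace each $Y_\sigma$ by the classifying space of its fundamental groupoid. This does not change $\pi_1$ of the homotopy colimit, and it turns all maps of the diagram into homotopy equivalences. The projection is then a quasifibration [Qu, §1], so $\pi_2K\to\pi_1Y_z\to\Gamma\to\pi_1K$ is exact. ∎

## 3 Geometries and linear models

In this section we set up the induction that produces $7$-large complexes. Fix $\varepsilon>0$, a prime $p$, and $\Bbbk=\overline{\mathbb F}_p$.

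A flag complex is *$7$-large* if it has no induced cycle of length $4$, $5$ or $6$. This property passes to full subcomplexes. We use two results from [JŚ].

* A flag complex is $7$-large if its vertex links are $7$-large and its edge loops of length at most $6$ are null-homotopic (Corollary 1.5 there).
* A finite connected $7$-large complex is aspherical and has hyperbolic fundamental group (Theorems 2.1 and 4.1 there).

**Definition 3.1.** A *geometry* $P$ is a finite set of points with a family of subsets, called *faces*. The family contains $\emptyset$ and the singletons, and is closed under intersection. Two points are *collinear* if they lie in a common face, and we require every *clique* (set of pairwise collinear points) to lie in a face. A *line* is a minimal face with more than one point. We call $P$ $7$-large if its clique complex is.

Let $J^\perp$ be the set of points collinear with every point of $J$. For faces $F$ and $J$, the set $F\cap J^\perp$ is a face: it equals $F\cap T$ for any face $T$ containing the clique $(F\cap J^\perp)\cup J$.

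**Definition 3.2.** An *arrangement* on $P$ assigns to each face $F$ a subspace $M_F$ of a finite-dimensional $\Bbbk$-space, with $M_\emptyset=0$, so that for all faces $J,J',E$,
$$(M_J+M_E)\cap(M_{J'}+M_E)=M_{J\cap J'}+M_E.\tag{M1}$$
A *letter* is an element $m$ of some $M_F$. The smallest such face is denoted $F(m)$.

A *word* $(m_1,\dots,m_r)$, with $m_a\in M_{F_a}$, is *reducible* if one can write $m_a=m_a'+m_a''$ in $M_{F_a}$ so that $m_1'=0$, $m_r''=0$, and each $F(m_a'')\cup F(m_{a+1}')$ is a clique. Different letters may come from different arrangements on $P$.

**Lemma 3.3.** *Put $E_r=\emptyset$. Recursively, let $J_a$ be the smallest face with $m_a\in M_{J_a}+M_{E_a}$, and put $E_{a-1}=F_{a-1}\cap J_a^\perp$. For $m\in M_{F_a}$, the word $(m,m_{a+1},\dots,m_r)$ is reducible if and only if $m\in M_{E_a}$. If $(m_1,\dots,m_r)$ is irreducible, then every $J_a$ is nonempty.*

*Proof.* The face $J_a$ exists by (M1). By downward induction, the word $(m,m_{a+1},\dots,m_r)$ is reducible exactly when $m_{a+1}\in M_{F_{a+1}\cap F(m)^\perp}+M_{E_{a+1}}$. This means that $J_{a+1}\subseteq F(m)^\perp$, that is, $F(m)\subseteq E_a$.

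Finally, $J_a=\emptyset$ implies $J_{a-1}=\emptyset$, and $J_1=\emptyset$ means that the whole word is reducible. ∎

Let $q$ be a power of $p$, $\mathbb K=\mathbb F_{q^2}$ and $\phi(t)=t^q$. Tensor products over $\Bbbk$ will be *twisted by $\phi$*, meaning that $w\otimes tw'=\phi(t)\,w\otimes w'$. Thus $w_1\otimes\dots\otimes w_r$ is $\phi^{a-1}$-semilinear in $w_a$.

Let $M$ be a space defined over $\mathbb K$ and spanned by nonzero rational vectors $\delta_x$, $x\in P$. Put $M_F=\operatorname{span}\{\delta_x:x\in F\}$. Let $A=\bigoplus_rA_r$ be the twisted tensor algebra of $M$ modulo the relations $M_FM_F=0$. A reducible word has product zero in $A$.

**Definition 3.4.** We call $M$ a *model of $P$ over $\mathbb K$* if (M1) holds and:

* (M2) every irreducible word has nonzero product in $A$;
* (M3) for every line $\ell$, each hyperplane of $M_\ell$ contains at most $\varepsilon|\ell|$ of the vectors $\delta_x$, $x\in\ell$.

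Property (M2) persists if we twist by an odd power $\phi^{2j+1}$. To see this, apply the $\mathbb K$-Frobenius of $M$, which preserves every $M_F$, $j(a-1)$ times to the $a$-th letter.

For a product $z$ of letters, put $\operatorname{Ann}_F(z)=\{m\in M_F:mz=0\}$. In a model, (M2) and Lemma 3.3 give
$$\operatorname{Ann}_F(z)=M_E\ \text{ for some face }E\subseteq F,\tag{3.1}$$
$$w\in M_F,\ \ M_Uwz=0\ \Longrightarrow\ w\in M_{F\cap U^\perp}+\operatorname{Ann}_F(z).\tag{3.2}$$
For (3.2), use a letter $m$ with $F(m)=U$, which exists because $\Bbbk$ is infinite.

**The next geometry.** Let $\mathbf G=1+A_1+\dots+A_6\subseteq A/A_{>6}$. This is a unipotent algebraic group over $\mathbb K$, and we identify $M_S$ with its subgroup $1+M_S$.

For a finite field $\mathbb K'\supseteq\mathbb K$, let $P(\mathbb K')$ be the subgroup generated by the groups $M_S(\mathbb K')$. Its nonempty faces are the cosets $gM_S(\mathbb K')$. We call $S$ the *direction* of such a face; points have direction $\emptyset$.

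**Lemma 3.5.** *$P(\mathbb K')$ is a geometry, and it is $7$-large if $P$ is.*

*Proof.* Faces are closed under intersection by (M1). Suppose that $m,m'$ are letters and that $1+m$ and $1+m'$ are collinear. Then $(1-m)(1+m')$ has no term of degree two. So $mm'=0$, and $F(m)\cup F(m')$ is a clique by (M2). Hence every clique through $1$ lies in a face.

An induced $s$-cycle in the link of $1$ gives nonempty cliques $F_1,\dots,F_s$ of $P$ such that $F_i\cup F_j$ is a clique exactly when $i,j$ are equal or cyclically adjacent. Suppose that such a configuration exists with $4\le s\le6$. Minimize first $s$ and then $\sum|F_i|$.

Since $P$ is $7$-large, some clique, say $F_1$, is not a singleton. Replacing $F_1$ by any one of its points $x$ creates a chord. By minimality of $s$, the point $x$ is then joined to all the $F_j$. So $F_1\cup F_3$ is a clique, a contradiction. Thus the vertex links are $7$-large.

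An edge loop of length $r\le6$ gives a relation $(1+m_1)\cdots(1+m_r)=1$. Its term of degree $r$ is $m_1\cdots m_r=0$, so the word is reducible. The decomposition can be taken over $\mathbb K'$, since all the subspaces involved are rational. The loop is then homotopic to the loop with the $r-1$ letters $m_a''+m_{a+1}'$. By induction it is null-homotopic. ∎

## 4 Extension theorem for linear models

This section is devoted to the inductive step.

**Theorem 4.1.** *Let $P$ have a model over $\mathbb F_{q^2}$. If $q'$ is a large odd power of $q$ and $\mathbb K'=\mathbb F_{q'^2}$, then $P'=P(\mathbb K')$ has a model over $\mathbb K'$.*

The model will be dual to a space of polynomials on $\mathbf G$ of degree about $q'^{3/2}$. This degree is small compared with $|\mathbb K'|$, which gives (M3). It is large compared with $q'$, which lets twisted forms single out individual faces and gives (M2).

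Constants in this section do not depend on $q'$. The group $\mathbf G$ is kept fixed, but all tensor products and all products of letters are now twisted by $t\mapsto t^{q'}$. Faces of $P'$ are written $\mathsf E,\mathsf F,\dots$.

### 4.1 A compactification

For each face $S$ of $P$, including $\emptyset$, choose a rational complement $C_S$ of $M_S$ in $M$. Let $\mathbf H_S$ be the affine space of those $g\in\mathbf G$ whose degree one part $g_1$ lies in $C_S$. Multiplication $\mathbf H_S\times M_S\to\mathbf G$ is an isomorphism of varieties. Let $y_S:\mathbf G\to\mathbf H_S$ be the projection.

Choose a finite-dimensional space $L_S$ of right $M_S$-invariant regular functions on $\mathbf G$. We require it to be defined over $\mathbb K$, to be stable under left translations, and to contain $1$ and the coordinates of $y_S$. Evaluation embeds $\mathbf H_S$ as a closed subvariety of the affine chart $\{1\ne0\}$ of $\mathbb P(L_S^*)$.

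Let $X$ be the closure of $\mathbf G$ in $\prod_S\mathbb P(L_S^*)$, and denote the projections again by $y_S$. The group $\mathbf G$ acts on $X$. The Segre coordinate ring is $R=\bigoplus R_d$, where $R_1$ is spanned by the products $\prod_Sf_S$ with $f_S\in L_S$. For $\mathsf F=gM_S(\mathbb K')$, let $\overline{\mathsf F}$ be the closure of $gM_S$ in $X$.

The open set $X^S=y_S^{-1}(\mathbf H_S)$ is isomorphic to $\mathbf H_S\times y_S^{-1}(1)$ via the action. It is reduced and $\mathbf G$ is dense in it, so the fiber is reduced and equals $\overline{M_S}$. Therefore
$$X^S\cong\mathbf H_S\times\overline{M_S},\qquad \overline{M_T}\cap X^S\cong(M_T\cap C_S)\times\overline{M_S}\quad\text{for }T\supseteq S.\tag{4.1}$$
In particular $\overline{gM_S}=y_S^{-1}(y_S(g))$.

**Lemma 4.2.** *As sets, $\overline{\mathsf F}\cap\overline{\mathsf F'}=\overline{\mathsf F\cap\mathsf F'}$.*

*Proof.* Let $S,S'$ be the directions. Suppose that $g=y(1+m)=y'(1+m')$ with $y=y_S(g)$ and $y'=y_{S'}(g)$. Then $y_1'-y_1=m-m'$ determines $m$ linearly modulo $M_S\cap M_{S'}=M_{S\cap S'}$. So $y_{S\cap S'}=\rho(y_S,y_{S'})$ for a morphism $\rho$ defined over $\mathbb K$. By density, this identity holds on $X^S\cap X^{S'}$.

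If $v\in\overline{\mathsf F}\cap\overline{\mathsf F'}$, then $g=y_{S\cap S'}(v)$ is thus a $\mathbb K'$-point, and $v\in\overline{gM_{S\cap S'}}$. This forces $g\in\mathsf F\cap\mathsf F'$, and the lemma follows. ∎

The regularity of a homogeneous ideal is bounded in terms of the number of variables and the degrees of its generators, over any field [CS]. Up to translation there are only finitely many $\overline{\mathsf F}$. Working in $\operatorname{Sym}R_1$, we obtain constants $2\le b\le b_1$ with the following properties.

* (R1) The ideals of $X$ and of all unions $\overline{\mathsf F}\cup\overline{\mathsf F'}$ are generated in degrees at most $b$.
* (R2) Two ideals generated in degrees at most $b$ that define the same subscheme agree in all degrees at least $b_1$.
* (R3) Let $\mathfrak b$ be generated in degrees at most $b$, and let $h$ be a form of degree $b$ that lies in $\mathfrak b$ locally at a point $v$. Then $uh\in\mathfrak b$ for some form $u$ of degree $b_1$ with $u(v)\ne0$.

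Let $M^{(d)}_{\mathsf F}\subseteq R_d^*$ be the annihilator of the ideal $I_{\mathsf F}$ of $\overline{\mathsf F}$.

**Lemma 4.3.** *For $d\ge b_1$, the spaces $M^{(d)}_{\mathsf F}$ form an arrangement.*

*Proof.* By (R1) and (R2), it suffices to check locally at each $v\in X$ that
$$(I_{\mathsf J}\cap I_{\mathsf E})+(I_{\mathsf J'}\cap I_{\mathsf E})=I_{\mathsf J\cap\mathsf J'}\cap I_{\mathsf E}.$$
This is clear unless $v\in\overline{\mathsf J}\cap\overline{\mathsf J'}$. In that case, translate the smallest face whose closure contains $v$ to the identity. By (4.1), the proper ideals among these are pulled back, along a flat map, from linear subspaces $M_T\cap C_S$. By (M1) for $P$, those subspaces have a common adapted basis. The identity then becomes distributivity for monomial ideals. ∎

Put $d=\lfloor q'^{3/2}\rfloor$. Let $\delta_x\in R_d^*$ be evaluation at $x\in P'$, and let $M'$ be the span of these vectors.

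A function in $R_d$ restricts to each coset $gM_S$ as a polynomial of degree $O(d)=o(|\mathbb K'|)$. So for large $q'$, the vectors $\delta_x$, $x\in\mathsf F$, span $M^{(d)}_{\mathsf F}$, and (M3) holds. It remains to prove (M2).

### 4.2 Localizing a functional

Write $f\circ m$ for the functional $g\mapsto m(fg)$. Put $e=2q'\max_S\dim L_S$ and $\nu=\dim R_b$. A nonzero functional $m$ is *localized at $v\in X$* if every form of degree at most $\nu e$ that does not vanish at $v$ acts injectively on $R_b\circ m$.

**Lemma 4.4.** *Let $m\in R_d^*$ and $h\in R_b$, with $h\circ m\ne0$. There are a point $v$ and a form $u$ of degree $O(q')$ such that $u\circ m$ is localized at $v$ and $hu\circ m\ne0$.*

*Proof.* Put $t=\nu^2e$. We claim that the forms of degree $t$ in $\operatorname{Sym}R_1$ that kill $h\circ m$ have a common zero $v$. Otherwise they would contain a regular sequence of length $\dim R_1$. They would then generate everything in degree $d-b\ge t\dim R_1$, contradicting $h\circ m\ne0$. By (R1), $v\in X$.

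If some form of degree at most $\nu e$, nonzero at $v$, is not injective on $R_b\circ m$, apply it to $m$. This lowers $\dim R_b\circ m$, so the process stops after at most $\nu$ rounds. The product $u$ of the forms used has degree at most $t$ and is nonzero at $v$. Hence $uh\circ m\ne0$. ∎

**Lemma 4.5.** *Let $m_a$ be localized at $v_a$ for $1\le a\le r$. If $\theta\in R_e^{\otimes r}$ does not vanish at $(v_1,\dots,v_r)$, then $\theta$ acts injectively on $\bigotimes_aR_b\circ m_a$.*

*Proof.* Fix $a$ and put $W=R_b\circ m_a$. Write $R_e=\Bbbk u_a\oplus\mathfrak n_a$, where $\mathfrak n_a$ consists of the forms vanishing at $v_a$. Define a decreasing filtration by
$$W^0=W,\qquad W^{i+1}=\{\mu\in W:u_a\circ\mu\in\mathfrak n_a\circ W^i\}.$$
Its limit satisfies $u_a\circ W^\infty\subseteq\mathfrak n_a\circ W^\infty$. By the determinant trick, $W^\infty$ is killed by a form of degree at most $\nu e$ that is nonzero at $v_a$. So $W^\infty=0$.

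Filter the target by taking the whole space in level $0$ and $\mathfrak n_a\circ W^i$ in level $i+1$. Then $u_a$ is injective on the associated graded space, while $\mathfrak n_a$ raises the level. For the tensor product filtration, $\theta$ therefore induces a nonzero multiple of $u_1\otimes\dots\otimes u_r$, which is injective. ∎

The next lemma is the reason for the twist.

**Lemma 4.6.** *For $v_1,\dots,v_r\in X$ there is $\theta\in R_e^{\otimes r}$, nonzero at $(v_1,\dots,v_r)$, with the following property. It vanishes at $(x_1,\dots,x_r)\in P'^r$ whenever some $x_a,x_{a+1}$ lie in a face whose closure does not contain both $v_a$ and $v_{a+1}$.*

*Proof.* Fix $a$ and $S$, and put $\eta=y_S(v_a)$ and $\eta'=y_S(v_{a+1})$. Use $\mathbb K'$-rational coordinates $y_i$ on $\mathbb P(L_S^*)$. We find a twisted form that is nonzero at $(\eta,\eta')$ and vanishes at $(y,y)$ for every $\mathbb K'$-point $y$, except when $y=\eta=\eta'$.

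* If $\eta\ne\eta'$, use a suitable $y_i^{q'}\otimes y_j-y_j^{q'}\otimes y_i$. Its value at $(y,y')$ is $(y_iy_j'-y_jy_i')^{q'}$.
* If $\eta=\eta'$ is not rational, use a suitable $y_i\otimes y_j^{q'}-y_j\otimes y_i^{q'}$. Its value at $(y,y)$ is $y_iy_j^{q'^2}-y_jy_i^{q'^2}$.
* If $\eta=\eta'$ is rational, choose the coordinates so that $\eta=(1:0:\dots:0)$. The form $n_i=y_i^{q'-1}\otimes y_i^{q'-1}$ has value $y_i^{q'^2-1}$ at $(y,y)$. Use $n_0\prod_{i\ge1}(n_0-n_i)$.

Each form has degree at most $e/2$ in each variable. Multiply them over all $a$ and $S$, and adjust the degrees by linear forms that are nonzero at the $v_a$. ∎

### 4.3 Proof of (M2)

Let $(m_1,\dots,m_r)$ be irreducible, with $m_a\in M^{(d)}_{\mathsf F_a}$. We need an element of $R_d^{\otimes r}$ that pairs nontrivially with $m_1\otimes\dots\otimes m_r$ and vanishes on all tuples with two consecutive collinear entries.

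**Reduction to localized letters.** Apply Lemma 3.3 on both sides of position $a$. With the other letters fixed, the word is reducible exactly when $m_a\in M^{(d)}_{\mathsf E}+M^{(d)}_{\mathsf E'}$, for two faces $\mathsf E,\mathsf E'$ that do not depend on $m_a$ or on its degree. By (R1), some $h\in R_b$ vanishing on $\overline{\mathsf E}\cup\overline{\mathsf E'}$ has $h\circ m_a\ne0$.

By Lemma 4.4, we can replace $m_a$ by a localized functional $u\circ m_a$ and keep the word irreducible. The factor $u$ can be absorbed into the element that we seek. Do this once for each $a$, and drop the degree superscripts.

Now $m_a$ is localized at a point $v_a$. The ideal $I_{\mathsf F_a}$ kills $m_a$, so $v_a\in\overline{\mathsf F}_a$. Let $\mathsf E_a$ and $\mathsf J_a\ne\emptyset$ be given by Lemma 3.3.

**Local coordinates.** Let $F_a$ be the direction of $\mathsf F_a$. Let $g_aM_{S_a}(\mathbb K')$ be the smallest face whose closure contains $v_a$. For a face $U\supseteq S_a$ of $P$, put $U^a=g_aM_U(\mathbb K')$.

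If the closure of some face contains both $v_a$ and $v_{a+1}$, let $T_a$ be the direction of the smallest such face. Otherwise $T_a$ is undefined. When $T_a$ is defined, the faces with this property are the $T^a=T^{a+1}$ with $T\supseteq T_a$.

Let $\xi_a(x)\in M$ be the degree one part of $y_{S_a}(g_a^{-1}x)$. Then $\xi_a(U^a)\subseteq M_U$. Choose $u_a\in R_1$, nonzero at $v_a$, to be a product of elements of the spaces $L_S$ in which the factor from $L_{S_a}$ is $1$.

Let $H$ be the space of polynomials of degree at most two on $M$. For $h\in H$ put $\hat h=u_a^b\,h(\xi_a)\in R_b$. Let $\Lambda_a\subseteq H^*$ consist of the functionals $h\mapsto m_a(f\hat h)$, where $f$ is any form of complementary degree. Then:

* (a) Some $\mu\in\Lambda_a$ has $\mu(1)\ne0$.
* (b) $\Lambda_a$ kills the polynomials that vanish on $M_{F_a}$.
* (c) Let $I,E$ be faces between $S_a$ and $F_a$. If $\Lambda_a$ kills a set of generators of the ideal of $M_I\cup M_E$, then $m_a\in M_{I^a}+M_{E^a}$.

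Fact (a) holds because $m_a$ is localized, and (b) holds because $m_a\in M_{\mathsf F_a}$.

For (c), the corresponding forms $\hat h$, together with $I_{\mathsf F_a}$, generate an ideal that kills $m_a$. By (4.1), this ideal agrees near $v_a$ with the ideal of $\overline{I^a}\cup\overline{E^a}$. By (R3) and localization, every form of degree $b$ in the latter ideal kills $m_a$. Now apply (R1).

We apply $\mu\in\Lambda_a$ coordinatewise to vector-valued polynomials, and write $w$ for the identity map of $M$. By (b), the vectors $\mu(w)$ and $\mu(\lambda w)$ lie in $M_{F_a}$, for every linear form $\lambda$.

**Tests.** An *$a$-test* is a function $\Psi(w_a,\dots,w_r)$ on $M^{r-a+1}$, with values in some $A_s$, that satisfies two conditions.

* Its coordinates lie in the twisted tensor power of $H$.
* It vanishes whenever, for some $a\le c<r$, the face $T_c$ is defined and $w_c,w_{c+1}\in M_T$ for a face $T\supseteq T_c$.

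The test is *scalar* if $s=0$. It is *open* if $s\ge1$ and $\Psi\in M_TA_{s-1}$ whenever $w_a\in M_T$, for any face $T$.

The *values* of $\Psi$ are the elements $(\mu_a\otimes\dots\otimes\mu_r)(\Psi)$ with $\mu_c\in\Lambda_c$. Let $\mathcal Z_a$ be the set of values of open $a$-tests that are products of letters.

**Claim 4.7.** *For every $a$:*

1. *Some scalar $a$-test has a nonzero value.*
2. *If $U\supseteq S_a$ and $M_U\mathcal Z_a=0$, then $U^a\cup\mathsf J_a$ is a clique.*

*Proof.* We use downward induction on $a$. In (2), put $I=F_a\cap U^\perp\supseteq S_a$. It suffices to prove that $m_a\in M_{I^a}+M_{\mathsf E_a}$, since then $\mathsf J_a\subseteq I^a$.

*Case 1: $a=r$, or $T_a$ is undefined, or $M_{T_a}\mathcal Z_{a+1}\ne0$.* Then there is a scalar $a$-test $\psi$ that does not involve $w_a$ and has a nonzero value. In the three situations take, respectively:

* the constant $1$;
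* the test given by (1) for $a+1$;
* a coordinate of $c\Psi$, for a suitable $c\in M_{T_a}$ and a suitable open $(a+1)$-test $\Psi$.

This proves (1). The open test $\psi w_a$ shows that $\mathcal Z_a$ contains a nonzero multiple of each $\mu(w)$. By (3.2), $\mu(w)\in M_I$ for all $\mu\in\Lambda_a$. So $m_a\in M_{I^a}$ by (c).

*Case 2: $T_a$ is defined and $M_{T_a}\mathcal Z_{a+1}=0$.* Put $\mathcal Y=\mathcal Z_{a+1}\cup M_{T_a}$. Each $z\in\mathcal Y$ is a value of an $(a+1)$-test $\Psi_z$ such that $w_a\Psi_z$ is an open $a$-test. For $z\in\mathcal Z_{a+1}$, take the corresponding open test. For $z\in M_{T_a}$, take $z$ times a scalar test with value $1$.

By (3.1), the annihilator of $\mathcal Y$ in $M_{F_a}$ is $M_E$ for some face $E$, and $E\supseteq S_a$. Since $M_EM_{T_a}=0$, the set $E\cup T_a$ is a clique. Let $U'$ be the smallest face containing it. By (3.1) again, $M_{U'}\mathcal Z_{a+1}=0$. So (2) for $a+1$ shows that $E^a\cup\mathsf J_{a+1}$ is a clique. Hence $E^a\subseteq\mathsf E_a$.

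The linear forms vanishing on $M_E$ are spanned by those vanishing on $M_{F_a}$ together with the forms $\lambda(w)=\chi(wz)$, where $z\in\mathcal Y$ and $\chi$ is a linear functional on $A$. The scalar test $\chi(w_a\Psi_z)$ has every $\mu(\lambda)$ among its values. If these all vanished, (b) and (c) would give $m_a\in M_{E^a}$, so that $\mathsf J_a=\emptyset$. This proves (1).

The open tests $w_a\Psi_z$ and $\chi(w_a\Psi_z)w_a$ show that $\mathcal Z_a$ contains $\mu(w)z$ and $\mu(\lambda w)$. By (3.2),
$$\mu(w)\in M_I+\operatorname{Ann}_{F_a}(z)\quad\text{for all }z\in\mathcal Y,\qquad\mu(\lambda w)\in M_I.$$
By (M1), the first condition gives $\mu(w)\in M_I+M_E$.

Thus $\Lambda_a$ kills the linear forms vanishing on $M_I+M_E$. It also kills the products of a linear form vanishing on $M_E$ with one vanishing on $M_I$. These generate the ideal of $M_I\cup M_E$, so (c) finishes the proof. ∎

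Let $\psi$ be a scalar $1$-test with a nonzero value. Apply $h\mapsto\hat h$ in each variable to obtain $\hat\psi\in R_b^{\otimes r}$, and take $\theta$ from Lemma 4.6.

Suppose that $x_a,x_{a+1}$ lie in a face. If its closure contains $v_a$ and $v_{a+1}$, then $\hat\psi$ vanishes at the tuple. If not, $\theta$ does. On the other hand, $\theta\hat\psi\circ(m_1\otimes\dots\otimes m_r)\ne0$ by Lemma 4.5. A suitable multiple of $\theta\hat\psi$ is the required element. This proves (M2) and Theorem 4.1. ∎

## 5 Vanishing of cohomology for colored geometries

Here we prove Theorems 1.4 and 1.1. Our colored complexes have no chamber-transitive symmetry, so we use the following form of Garland's criterion.

**Theorem 5.1** ([BŚ], [Op]). *Let $\Delta$ be a finite pure $j$-dimensional simplicial complex. Suppose that $\Delta$ and its links of positive dimension are connected. Suppose also that the simple random walk on every $1$-dimensional link has second eigenvalue less than $1/j$. Then $H^i(\Delta,\pi)=0$ for $1\le i<j$ and every unitary local system $\pi$.*

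### 5.1 The tower

Put $k=n+2$ and $\varepsilon=1/(4k^2)$. Let $P_0$ consist of two non-collinear points. Two basis vectors form a model of $P_0$ over $\mathbb F_{p^2}$. Theorem 4.1 and Lemma 3.5 give $7$-large geometries $P_j=P_{j-1}(\mathbb K_j)$ for $1\le j\le k$. The last field $\mathbb K_k$ will be chosen later.

Points have *rank* $0$, and a face with nonempty direction $S$ has rank one more than $S$. The faces strictly above a face of rank $r<j$ in $P_j$ form a copy of the poset of nonempty faces of $P_{j-1-r}$. In particular, each face of rank $j-1$ is the intersection of exactly two maximal faces.

The geometry $P_1$ is a $p$-group of class at most $6$, generated by two subgroups. View its lines as vertices and its points as edges. We choose $p$ so large that this bipartite graph has second eigenvalue less than $1/k$.

To see that this is possible, we follow [EJK]. The eigenvalue is the largest cosine between the fixed spaces of the two subgroups in a nontrivial irreducible representation $\pi$. Let $\lambda_c$ be its supremum over $p$-groups of class at most $c$. The cosine is zero if $\dim\pi=1$, so $\lambda_1=0$. Otherwise $\dim\pi\ge p$, and the center acts trivially on $\pi\otimes\bar\pi$. Splitting off the trivial summand gives $\lambda_c^2\le1/p+\lambda_{c-1}$.

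For a set $\Sigma$ of points of $P_j$, let $\mathcal F_\Sigma$ be the poset of faces meeting $\Sigma$. Let $\mathsf F\in\mathcal F_\Sigma$ have direction $E\ne\emptyset$. For a subspace $H\ne0$ spanned by some of the $\delta_x$, $x\in E$, let $\Pi_H$ be the orthogonal projection of $\ell^2(\Sigma\cap\mathsf F)$ onto the functions that are constant on cosets of $H$. Write $\Pi_x$ when $H=\Bbbk\delta_x$.

We call $\Sigma$ *good* if, for all such $\mathsf F$, the second eigenvalue of $|E|^{-1}\sum_{x\in E}\Pi_x$ is less than $1$, and is at most $3\varepsilon$ when $\mathsf F$ has rank two. The first condition says that $\Sigma\cap\mathsf F$ is connected by lines.

**Lemma 5.2.** *Let $\Sigma$ be the complement of a possibly empty face $\mathsf T$ in $P_j$, $j\ge1$. Then $\Sigma$ is good and $\mathcal F_\Sigma$ is connected.*

*Proof.* The geometry $P_j$ and each of its faces are connected by lines. If $\mathsf T\neq\emptyset$, contract each translate of $\mathsf T$ to a point. The result is a finite connected vertex-transitive graph, and such a graph has no cut vertex. So $\Sigma$ is connected by lines. The same argument applies inside each face.

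On a complete face of rank two, the eigenvectors are the additive characters. By (M3), the nontrivial eigenvalues are at most $\varepsilon$. A line meeting $\Sigma$ loses at most one point. So for a function on $\Sigma$ extended by zero, removing $\mathsf T$ at most doubles $\langle\Pi_xf,f\rangle$. The second eigenvalue is therefore at most $2\varepsilon$. ∎

**Lemma 5.3.** *Let $\Sigma\subseteq P_j$ be good.*

1. *$H^i(\mathcal F_\Sigma,\pi)=0$ for $1\le i<j$ and every unitary local system $\pi$.*
2. *If $\mathsf F\in\mathcal F_\Sigma$ has rank $r$, its proper subfaces in $\mathcal F_\Sigma$ form a poset with reduced rational homology only in degree $r-1$.*

*Proof.* Assume $j\ge2$, the other cases being trivial. The order complex of $\mathcal F_\Sigma$ subdivides a pure $j$-dimensional complex $\Delta$, obtained by erasing the vertices of rank $j-1$. A top simplex of $\Delta$ is a flag $\mathsf F_0<\dots<\mathsf F_{j-2}$ together with the two maximal faces through some face of rank $j-1$ above it. The posets in (2) occur as links in $\Delta$. We check the link conditions of Theorem 5.1.

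If a simplex contains a point, its link is a link in the corresponding complex for all of $P_{j-1}$, or that complex itself. These are handled by induction and Lemma 5.2, starting with the graph of $P_1$.

Otherwise, let $\mathsf F$ be the intersection of the members of a nonempty simplex. If $\mathsf F$ is a line, a link of positive dimension is a join. It is connected, and it is complete bipartite if it is a graph.

If $\mathsf F$ has higher rank, the link is connected because $\Sigma\cap\mathsf F$ is connected by lines. If this link is a graph, it is the point–line graph of a face of rank two. Its second eigenvalue is then at most $\sqrt{3\varepsilon}<1/k$.

Now apply Theorem 5.1 to the components of $\Delta$ and to its links. ∎

### 5.2 Random windows

Let $T_1,\dots,T_t$ be the maximal faces of $P_{k-1}$. Put $L=2t$ and $\Omega=\{0,\dots,L\}^D$. For each $j$, tile $\mathbb Z^D$ by the boxes $\prod_i\{a_i,\dots,a_i+t-1\}$ with all $a_i\equiv j\pmod t$. Two points that differ by a unit vector are separated by exactly one of these $t$ tilings.

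To each maximal face of $P_k$ with direction $T_j$, assign a *window*: a uniformly random box of the $j$-th tiling that meets $\Omega$. The choices are independent. For a nonempty face $\mathsf F$, let $W(\mathsf F)$ be the intersection of $\Omega$ with the windows of all maximal faces containing $\mathsf F$.

For a point $x$, the box $W(x)$ has at most one element. If it has one, that element is the *color* of $x$. Let $\Sigma_z$ be the set of points of color $z$.

**Lemma 5.4.** *If $\mathbb K_k$ is large, the windows can be chosen so that every $\Sigma_z$ is nonempty and good, and meets every face $\mathsf F$ with $z\in W(\mathsf F)$.*

*Proof.* Put $\omega=|\mathbb K_k|$ and let $\omega\to\infty$. Fix $z$. Call a subset of a face *open* if all maximal faces containing it have $z$ in their windows. With high probability some maximal face is open.

Let $\alpha$ be a coset of $H(\mathbb K_k)$ in a face with direction $E$, where $H$ is as above. Let $w=0$, or let $w$ be a nonzero $\mathbb K_k$-multiple of some $\delta_c\notin H$ with $c\in E$. Condition on $\alpha$ and $\alpha+w$ being open, and count the $x\in\alpha$ with $x,x+w\in\Sigma_z$.

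For $w\ne0$, the faces with direction $T_j$ through $x$ and through $x+w$ coincide exactly when $c\in T_j$. So the expected count is $\kappa|\alpha|$. Here $\kappa>0$ is a constant depending only on $z$, on $H$, and, if $w\neq0$, on $c$.

Each remaining window affects at most $2|\alpha|/\omega$ terms, and each term depends on at most $2t$ windows. By McDiarmid's inequality, a deviation of $\eta|\alpha|$ has probability at most $2e^{-\eta^2\omega/2t}$. There are only polynomially many counts in $\omega$, over all $z$. So we may assume that every count equals $(\kappa+o(1))|\alpha|$. In particular, every open face meets $\Sigma_z$.

Let $H'=H+\Bbbk\delta_c$. Inside a coset of $H'$, the operator $\Pi_H\Pi_c\Pi_H$ is a reversible Markov chain on the open cosets of $H$. It moves from $\alpha$ to $\alpha+w$ with probability
$$\frac1{|\alpha\cap\Sigma_z|}\sum_{\substack{x\in\alpha\\ x,\,x+w\in\Sigma_z}}\frac1{|(x+\mathbb K_k\delta_c)\cap\Sigma_z|}.$$
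For $w\ne0$ this equals $(\kappa'+o(1))/\omega$, with $\kappa'$ independent of $\alpha$ and $w$. For $w=0$ it is $O(1/\omega)$.

So all rows are $o(1)$-close to the uniform distribution in total variation, and the second eigenvalue is $o(1)$. Hence $\|\Pi_H\Pi_c-\Pi_{H'}\|=o(1)$. By induction, a product of boundedly many $\Pi_x$ is $o(1)$-close to the projection attached to the span of the corresponding $\delta_x$.

Taking all $x\in E$ shows that the trace of $\Sigma_z$ on the face is connected by lines. If $E$ is a line, expand the $|E|$-th power of $|E|^{-1}\sum\Pi_x$. By (M3), a random $|E|$-tuple of directions fails to span $M_E$ with probability at most $2^{|E|}\varepsilon^{|E|}$. So the second eigenvalue is at most $2\varepsilon+o(1)$. ∎

Let $Y_\Omega$ be the full subcomplex of the clique complex of $P_k$ on the points that have a color. It is $7$-large. It is a colored complex, because the colors of a simplex lie in one window.

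**Proposition 5.5.** *All steps in $Y_\Omega$ are $n$-equivalences. Moreover, $H^i(Y_z,\pi)=0$ for $1\le i\le n$ and every unitary local system $\pi$.*

*Proof.* For $Z\subseteq\Omega$, let $\mathcal F_Z$ be the poset of faces with $W(\mathsf F)\cap Z\ne\emptyset$. By Lemma 5.4, these are the faces that contain a point with color in $Z$.

Send a simplex to the smallest face containing it. The preimage of the subfaces of $\mathsf F$ is a nonempty simplex. So by Quillen's Theorem A [Qu], this map is a homotopy equivalence $Y_Z\to\mathcal F_Z$, natural in $Z$. The second assertion now follows from Lemma 5.3.

Consider a step $Y_{Z\setminus z}\subseteq Y_Z$, in coordinates where $Z$ is an order ideal. A box containing $z$ meets $Z\setminus z$ exactly when it contains $z-e_i$ for some $i$ with $z_i>0$. For each such $i$, one tiling $j(i)$ separates $z$ from $z-e_i$. Put $T=\bigcap_iT_{j(i)}$. The new faces of $\mathcal F_Z$ are then those with $z\in W(\mathsf F)$ whose direction is contained in $T$.

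Add the new faces in order of increasing rank. When a face $\mathsf F$ of rank $r$ is added, its link is the join of two posets.

* The first consists of the proper subfaces of $\mathsf F$ that meet $\Sigma_z$. It has reduced rational homology only in degree $r-1$.
* The second consists of the faces above $\mathsf F$ whose direction is not contained in $T$. It is empty if $r=k$. Otherwise it is $\mathcal F_\Sigma$, where $\Sigma$ is the complement of a face in $P_{k-1-r}$. By Lemmas 5.2 and 5.3, it has reduced rational homology only in degree $k-1-r$.

So the link has reduced rational homology only in degree $k-1$. Every local system is trivial on the cone over the link. Hence the relative homology and cohomology of the step vanish outside degree $k=n+2$. ∎

*Proof of Theorem 1.4.* The box $\Omega$ is a staircase. By Observation 2.1, each component of $Y_\Omega$ contains exactly one component of each $Y_z$. Fix a component, and let $Y$ be its full subcomplex on the vertices with colors in $Z_K$.

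This complex is $7$-large, so it is aspherical and its fundamental group is torsion-free and hyperbolic. Now apply Propositions 5.5 and 2.2(1). ∎

*Proof of Theorem 1.1.* Assume (1), and start with a finite presentation complex $K$ of $Q$. Suppose that $K$ has dimension $j\le n$ and that $\widetilde K$ is rationally $(j-1)$-acyclic. Then $H_j(\widetilde K;\mathbb Q)$ is finitely generated over $\mathbb QQ$. By the rational Hurewicz theorem, it can be killed by attaching finitely many $(j+1)$-cells to $K$. We arrive at a finite $K$ with $\widetilde K$ rationally $n$-acyclic, and Theorem 1.4 gives (3).

Clearly (3) implies (2).

Assume (2). Then $N$ is finitely generated, so $Q$ is finitely presented. For any direct product, $H_j(N,\prod\mathbb Q\Gamma)$ equals $\prod\mathbb QQ$ for $j=0$ and vanishes for $0<j<n$. By the Hochschild–Serre spectral sequence, $H_i(Q,\prod\mathbb QQ)$ is a quotient of $H_i(\Gamma,\prod\mathbb Q\Gamma)=0$ for $1\le i\le n$. The Bieri–Eckmann criterion [Bi, Theorem 1.3] gives (1). ∎

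## 6 Finitely presented kernels

In this section we build a colored complex whose steps are isomorphisms on $\pi_1$. We start from a $2$-complex with connected descending links, and kill the cycles in those links by attaching cylinders. Put $L=7$. Call two colors in $Z_K$ *adjacent* if their supremum distance is at most $1$.

### 6.1 Labeled products

Number the sides of a regular right-angled hyperbolic pentagon by $\mathbb Z/5$. Let $U=(U_i)_{i\in\mathbb Z/5}$ be a system of disjoint finite sets, possibly empty. Write $|U|$ for the total number of its elements. The complex $B(U)$ has:

* a pentagon for each tuple $(x_j)\in\prod U_j$;
* an edge of type $i$ for each tuple $(x_j)_{j\ne i}$;
* a vertex of type $i$ for each tuple $(x_j)_{j\ne i,i+1}$.

Incidence is given by forgetting coordinates. The link of a vertex of type $i$ is the complete bipartite graph on $U_i\sqcup U_{i+1}$. So every subcomplex is locally CAT$(-1)$.

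A *labeling* by a finite set assigns a label to each vertex and marks some of the edges.

**Lemma 6.1.** *Given a finite set of labels and $s$, there is $c>0$ such that for all large $u$ the complex $B(U)$, with all $|U_i|=u$, has a labeling with the following property. Let $U'\subseteq U$ and $U'\subseteq U''$, with $|U''|\le s$. Let $B(U'')$ be labeled, in agreement with $B(U)$ on $B(U')$. Then a proportion at least $c$ of the injections $U''\to U$ that preserve types and fix $U'$ preserve the labeling.*

*Proof.* Label independently at random, and condition on the labels of $B(U')$. The expected proportion is at least a constant $2c>0$.

There are $O(u^j)$ cells with exactly $j\ge1$ coordinates outside $U'$. Each changes the proportion by $O(u^{-j})$. By McDiarmid's inequality, the probability of failure is exponentially small in $u$. There are only polynomially many cases. ∎

We apply the lemma twice. First take labels in $Z_K\times Z_K$ and $s=7$, and fix a resulting labeled complex $B(U^0)$. The *template* $C\subseteq B(U^0)$ consists of:

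* the vertices whose two colors are adjacent;
* the marked edges between such vertices along which the first colors are adjacent and the second colors are adjacent;
* the pentagons all of whose edges are included.

For $e=1,2$, the *$e$-th labeling* of $B(U^0)$ uses the $e$-th colors and marks exactly the edges of $C$.

Next take labels in $Z_K$ and $s=|U^0|+11$, and let $u$ be large. Let $X\subseteq B(U)$ consist of all vertices, the marked edges whose endpoints have adjacent colors, and the pentagons all of whose edges are included. Constants below do not depend on $u$.

An *$e$-copy* is an injection $\iota:U^0\to U$ that preserves types and the $e$-th labeling. An edge or pentagon of $\iota B(U^0)$ lies in $X$ exactly when it comes from $C$. So the vertex links of $\iota C$ are induced subgraphs of those of $X$, and $\iota C$ is locally convex.

Each $X_z$ is nonempty and connected. Given two vertices of color $z$, add one new element in each coordinate. By Lemma 6.1, we may require all new vertices to have color $z$ and all new edges to be marked. Both vertices are then joined to the pentagon on the new elements, by replacing one coordinate at a time.

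### 6.2 The cylinders

Fix a staircase $Z\subseteq Z_K$ with $|Z|>1$, and let $z$ be its last element. Let $i$ be the first index with $z_i>0$, and put $v=z-e_i$. No element of $Z$ has $i$-th coordinate larger than $z_i$. Therefore
$$\text{every color in }Z\text{ that is adjacent to }z\text{ is adjacent to }v.\tag{6.1}$$

Order the vertices of $X_Z$. First come those of color other than $z$. Then come those of color $z$, by type, and arbitrarily within each type. For a vertex $y$ of color $z$, whether a vertex of another type is lower than $y$ depends only on its color and type.

Let $\Lambda_y$ be the descending link of $y$ in $X_Z$. It is the bipartite graph formed by the cells at $y$ whose other vertices are all lower.

In $\Lambda_y$, any set of at most three vertices on one side has a common neighbor. Indeed, add one new element, give all new vertices the color $v$, mark all new edges, and use (6.1). So $\Lambda_y$ is nonempty and has diameter at most $3$.

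Any path of length four in $\Lambda_y$ can be shortened across two $4$-cycles. Hence each fundamental cycle of a breadth-first spanning tree is a product of boundedly many conjugates of $4$-cycles. So $\pi_1\Lambda_y$ is normally generated by $O(u^2)$ four-cycles. Choose such a family for every $y$ and every step. There are $O(u^5)$ cycles in total.

A chosen cycle consists of four pentagons around $y$. They form a complex $B(U')$ with $|U'|=7$. Give its vertices second colors equal to their first colors, except that $y$ receives the second color $v$. By Lemma 6.1 this pattern occurs in $B(U^0)$, and by (6.1) it lies in $C$. By Lemma 6.1 for $B(U)$, there is a $1$-copy $\iota_1$ that maps this occurrence onto the four pentagons. Choose one such copy for each cycle.

Now choose, one after another, a $2$-copy $\iota_2$ for each cycle. We require its image to be disjoint from that of its partner $\iota_1$. We also require it to share at most five elements with every $1$-copy chosen and with every earlier $2$-copy.

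A given copy shares six elements with only a proportion $O(u^{-6})$ of all injections. So the conditions exclude a proportion $O(1/u)$, which is less than the constant $c$ of Lemma 6.1. The choice is therefore possible.

Let $Y$ be obtained from $X$ by attaching, for each cycle, a cylinder $C\times[0,1]$ along $\iota_1$ and $\iota_2$. Its cells are at most $3$-dimensional, and their colors have diameter at most $3$. So $Y$ is a colored complex, and each $Y_z$ is connected.

**Lemma 6.2.** *Every step in $Y$ induces isomorphisms on $\pi_0$ and $\pi_1$.*

*Proof.* The complex $Y_Z$ is obtained from $Y_{Z\setminus z}$ by coning off, in order, the descending links of the vertices $y$ of color $z$. We show that these links are simply connected.

The descending link of $y$ is $\Lambda_y$ with some cones attached. There is one cone for each edge $\{\gamma\}\times[0,1]$ that joins $y$ to a lower vertex, where $\gamma$ is a vertex of $C$. Its base $\Lambda_\gamma$ is formed by the cells of $C$ at $\gamma$ whose other vertices are lower than $y$ at both ends of the cylinder.

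We claim that $\Lambda_\gamma$ is nonempty and connected. By symmetry, let $\gamma$ have colors $(z,z')$. It suffices to find a common neighbor for any set of at most two vertices on one side of $\Lambda_\gamma$. Add one new element to $U^0$, mark the new edges, and color the new neighbor of $\gamma$ by $(v,v)$.

Each new pentagon contains an old neighbor of $\gamma$, with colors $(z_1,z_1')$ say, and two further new vertices. If $z_1\ne z$, color these two vertices $(z_1,z_1)$ and $(v,v)$, in that order from the old neighbor. If $z_1=z$, color both $(v,v)$. By (6.1), the pentagon lies in $C$, and it is descending. Lemma 6.1 realizes this pattern, which proves the claim.

So the fundamental group of the descending link is a quotient of $\pi_1\Lambda_y$. Each chosen $4$-cycle lies in the base of the cone that comes from its own cylinder. Indeed, at the other end of that cylinder $y$ is replaced by a vertex of color $v$, and the other vertices of the four pentagons keep their colors and types. Hence the quotient is trivial. ∎

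**Lemma 6.3.** *The complex $Y$ is aspherical and $\pi_1Y$ is hyperbolic.*

*Proof.* The complex $Y$ is a graph of locally CAT$(-1)$ spaces, glued along locally convex subcomplexes. So it is aspherical, and $\pi_1Y$ is a finite graph of hyperbolic groups with quasiconvex edge groups. Such a group is hyperbolic if it acts acylindrically on its Bass–Serre tree ([BF], [Ka]).

Let $S$ be the system of elements shared by a $2$-copy and any other chosen copy, so $|S|\le5$. We check that the components of $X\cap B(S)$ are simply connected.

* If no $S_i$ is empty, then $B(S)$ is one pentagon. It lies in $X$ unless one of its edges is missing.
* If exactly one $S_i$ is empty, then $B(S)$ is a graph with at most two edges and no cycle.
* Otherwise $B(S)$ has no edges.

Work in the universal cover of a component of $X$. A lift of a component of a $2$-copy therefore has compact intersection with every other lift of a component of a chosen copy. Two distinct lifts from the same copy are disjoint.

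A nontrivial element stabilizing two such lifts would have its axis in both. So at the $\iota_2$-end of an edge of the tree, the stabilizer of that edge meets the stabilizer of any adjacent edge trivially. The middle edge of a path of length three has such an end. Hence paths of length three have trivial stabilizers, and the action is acylindrical. ∎

*Proof of Theorem 1.2.* If $Q$ is of type $F_3$, choose a finite $K$ with $\pi_1K=Q$ and $\pi_2K=0$. By Lemmas 6.2 and 6.3 and Proposition 2.2(2), the hyperbolic group $\pi_1Y$ maps onto $Q$ with kernel $\pi_1Y_z$. This kernel is finitely presented, since $Y_z$ is finite.

Conversely, hyperbolic groups are of type $F_3$, and a quotient of a group of type $F_3$ by a finitely presented normal subgroup is of type $F_3$ [Ge, Theorem 7.2.21]. ∎

*Proof of Corollary 1.3.* Let $Q$ have a finite aspherical presentation and unsolvable word problem [CM]. Write $Q=\Gamma/N$ as in Theorem 1.2. Membership in $N$ is then undecidable.

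For conjugacy we use a standard argument (see [BBMS]). Since $Q$ is not hyperbolic, there is $1\ne a\in N$. Its centralizer in $\Gamma$ is cyclic, and lies in $N$ because $Q$ is torsion-free. So $waw^{-1}$ is conjugate to $a$ in $N$ if and only if $w\in N$. Given $w$, one can compute $waw^{-1}$ as a word in the generators of $N$. Hence the conjugacy problem of $N$ is unsolvable. ∎
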